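\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\WW}{\mathbb W}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ok}{\mathcal O}
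\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fX}{\mathfrak X}
\newcommand{\pf}{\mathrm{perf}}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\tX}{\widetilde X}

\title[Shimura varieties without Shimura data]{Affine Deligne--Lusztig varieties and Shimura varieties without Shimura data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct analogues of the special fibers of compact Shimura varieties for simple groups of every type of rank at least two, including $G_2$, $F_4$ and $E_8$. They are smooth projective varieties over finite fields, with Hecke correspondences, a Serre--Tate theory, and compatible $\ell$-adic and crystalline realizations. For large $p$, every Newton point with adjoint slopes in $(-1,1)$ occurs. In part of this range the local systems cannot come from abelian varieties. The construction starts from classical Deligne--Lusztig varieties inside an affine Deligne--Lusztig variety, and thickens and algebraizes them one dimension at a time.
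\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{The main result}\label{ss:main}
Affine Deligne--Lusztig varieties are attached to any reductive group over a $p$-adic field and any relative position, and much of their geometry is known in great generality. For example, Zhou--Zhu \cite{ZZ} and Nie \cite{Nie} described their irreducible components in the affine Grassmannian in terms of the dual group, for all coweights. The interest in such results has a global origin: these varieties uniformize basic loci of Shimura varieties \cite{RZ}, where their components supply algebraic cycles \cite{XZ}. But a Shimura variety is available only for minuscule coweights, and never for $G_2$, $F_4$ or $E_8$. Over function fields, moduli spaces of shtukas remove this restriction. It is a basic problem to find their counterparts over number fields, cf.~\cite{Sch}.

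We construct such counterparts in characteristic $p$. On a Shimura variety, Deligne's axiom on Hodge types confines the Frobenius slopes of the adjoint representation to $[-1,1]$. We show that the strict form of this inequality can take the place of the Shimura datum.

Let $F$ be a totally real field of degree $d$, and let $p$ be an odd prime which is inert in $F$. Put $q=p^d$, write $\Q_q$ for $F\otimes\Q_p$, and write $\A^p$ for the finite adeles of $F$ away from $p$. Let $G$ be a split simple adjoint group over $\Z_p$ of rank at least $2$, with split maximal torus $T$ and root system $\Phi$. Let $I$ be a simply connected group over $F$ which is compact at all real places, with an identification $I^{\mathrm{ad}}_{\Q_q}=G_{\Q_q}$. We call a compact open subgroup $K\subset I(\A^p)$ \emph{small} if its image in $I(F\otimes\Q_\ell)$ is torsion free for some $\ell\neq p$.

On $X_*(T)_{\mathbb R}$ we use the norm $\|v\|=\max_{\alpha\in\Phi}|\alpha(v)|$. Fix an alcove $\fa$ and a word $\underline w=(s_1,\dots,s_N)$ in the simple affine reflections. Let $\ff_i$ be the panel of $\fa$ fixed by $s_i$. The \emph{width} of $\underline w$ is the length of the shortest closed path which visits these panels in order:
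$$\delta(\underline w)=\min\Big\{\sum_{i=1}^N\|x_{i+1}-x_i\|\ \Big|\ x_i\in\bar\ff_i,\ x_{N+1}=x_1\Big\}.$$
For instance, the translation by an element $\mu$ of the coroot lattice has a reduced word of width at most $\|\mu\|$.

Let $\Fl$ be the neutral component of the Witt vector affine flag variety of $G$ over $\F_q$ \cite{Zhu,BS}, and let $\varphi$ be its $q$-Frobenius. For $S\subset\{1,\dots,N\}$, let $Y_S^{\pf}$ be the space of tuples $(y_1,\dots,y_{N+1})$ in $\Fl$ such that $y_{N+1}=\varphi(y_1)$ and
$$\mathrm{inv}(y_i,y_{i+1})\in\{1,s_i\}\ \text{ for }i\in S,\qquad y_i=y_{i+1}\ \text{ for }i\notin S.$$
If $\underline w$ is a reduced word for $w$ and $S=\{1,\dots,N\}$, this is the Demazure compactification of the affine Deligne--Lusztig variety $X_w(1)$. We call $S$ \emph{spherical} if the $s_i$, $i\in S$, generate a finite group. In that case $Y_S^{\pf}$ is a disjoint union of compactified classical Deligne--Lusztig varieties.

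When $\delta(\underline w)<d$, we define in \S\ref{s:disp} a stack $\cD$ of \emph{displays}, with closed substacks $\cD_S$. Its perfection is the stack of local shtukas with Iwahori level and successive modifications bounded by $s_1,\dots,s_N$. It plays the role of the stack of $p$-divisible groups.

\begin{thmA}
Assume that every simple affine reflection occurs in $\underline w$, that $\delta(\underline w)<d$, and that $q>14^N$. Then there is a tower $(X_K)$ of smooth, projective, geometrically connected $\F_q$-varieties of dimension $N$, indexed by the small $K$ and equipped with an action of $I(\A^p)$, with the following properties.
\begin{enumerate}
\item If $K'$ is open and normal in $K$, then $X_{K'}\to X_K$ is an \'etale $K/K'$-torsor.
\item There is a Hecke invariant, formally \'etale map $X_K\to\cD$. The preimages $X_{S,K}$ of the $\cD_S$ are smooth of dimension $|S|$. In each of them the smaller ones form a normal crossings divisor with affine complement.
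\item For spherical $S$ we have $X_{S,K}^{\pf}=I(F)\backslash\big(Y_S^{\pf}\times I(\A^p)/K\big)$.
\item The adjoint isocrystal of the display is a convergent $F$-isocrystal $\cE$ on $X_K$ with monodromy group $G$. For every $\ell\neq p$ and every isomorphism $\Qpb\cong\Qlb$ there is an embedding $\tau:F\to\Qlb$ such that $\cE$ and $\LL_\tau$ have the same Frobenius polynomials at all closed points. Here $\LL_\tau$ is the local system attached to the tower and to $\Lie(I)\otimes_{F,\tau}\Qlb$.
\end{enumerate}
\end{thmA}

Parts (2) and (3) are analogues of the theorems of Serre--Tate and Rapoport--Zink. Applying the theorem to translations, we obtain the following.

\begin{thmB}
Let $p>14^{|\Phi^+|}$. Let $\nu\in X_*(T)_\Q$ be dominant with $0<\|\nu\|<1$, and suppose that $\mu=d\nu$ lies in the coroot lattice. Then there is a tower as in Theorem A, of dimension $\langle2\rho,\mu\rangle$, whose open stratum has Newton point $\nu$.
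\end{thmB}

Suitable $F$ and $I$ exist for all $p$, $d$ and $G$ \cite{BH}, so every such $\nu$ occurs. The constant $1$ cannot be increased in general. Indeed, if $\nu$ is $c$ times a minuscule coweight, the adjoint slopes are $-c,0,c$. For $c>1$, Drinfeld--Kedlaya \cite{DK} show that no irreducible $F$-isocrystal has these generic slopes.

\begin{thmC}
In Theorem B, suppose that $G$ has type $E_8$ and that $\|\nu\|>1/2$. Let $\tau$ be as in Theorem A (4), and let $X'$ be any variety dominating $X_K$. Then $\LL_\tau|_{X'}$ does not lie in the Tannakian category generated by the Tate modules of abelian schemes over $X'$.
\end{thmC}

For example, a cubic field $F$ and the highest coroot $\mu$ of $E_8$ give such varieties of dimension $58$.

\subsection{Previous results}
B\"ultel \cite{Bu1} discovered that in characteristic $p$ every semisimple group occurs in the monodromy of a family of abelian varieties over a curve. In \cite{Bu2} he used tensor constructions on abelian varieties to define moduli spaces, and obtained models of certain Shimura varieties of non-abelian type at suitable primes; see also \cite{Par}. These constructions take place within abelian motives, so by Theorem C they cannot give the full range of Theorem B. For exceptional Shimura varieties, Bakker--Shankar--Tsimerman \cite{BST} construct canonical integral models at large primes, starting from the variety in characteristic zero. We have no such variety to start from.

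Our displays are modeled on those of Zink \cite{Zink} and B\"ultel--Pappas \cite{BP}, and we follow Lau \cite{Lau} in defining the structure group through a graded ring. The positivity in \S\ref{ss:hasse} is an affine version of an argument of Deligne--Lusztig \cite[\S9]{DL}, related to the Hasse invariants of \cite{GK}. Proposition \ref{p:rossi} is an algebraic form of the theorem of Rossi and Andreotti--Siu \cite{Ros,AS} that pseudoconcave ends of dimension at least three can be filled in, and we claim no novelty for it.

\subsection{Some features of the method}
We use neither abelian varieties nor a moduli problem. The only global datum is a lattice in $I(\Q_q)$, which prescribes how certain classical Deligne--Lusztig varieties are glued. Thus the usual logic of $p$-adic uniformization is reversed: the global variety is recovered from a part of its basic locus.

The inequality $\delta(\underline w)<d$ is used three times. It gives displays a Grothendieck--Messing theory, it provides their isocrystals with a connection, and it rules out cusps. The assumption on the rank makes all strata of dimension at most two spherical, so that we only have to algebraize in dimension at least three.

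\subsection{Overview of the proof}
We construct $X_{S,K}$ by induction on $S$. The smaller strata glue to a projective scheme with normal crossings. By deformation theory it has a unique smooth formal thickening which is formally \'etale over $\cD_S$. A suitable divisor supported on the smaller strata has ample normal bundle, so the thickening is the completion of a normal projective variety $X$ with finitely many singular points. The display extends to the smooth locus $U$.

The main difficulty is to prove that $U=X$. Using Lefschetz theorems and the existence of companions, we show that the isocrystal on $U$ is overconvergent. Its slopes then force it to have good reduction on an alteration of $X$. Next we expand functions near a singular point $x$ in the deformation coordinates of the display. The Hodge index theorem shows that the Taylor coefficients have no poles on the alteration. This yields a map from a smooth deformation space to the germ of $X$ at $x$, which turns out to be the quotient by a finite group. A comparison with the $\ell$-adic tower shows that the group is trivial.

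\begin{rem}
We treat only Iwahori level, in Demazure form. We prove uniformization for the spherical strata, not for the whole basic locus, and we do not compute the zeta function of $X_K$. The bound $q>14^N$ is used only in Lemma \ref{l:hasse}, and we have not tried to optimize it.
\end{rem}

\subsection{Organization of the paper}
The results that we quote are collected in \S\ref{s:prelim}. Displays are studied in \S\ref{s:disp}, and the algebraization is carried out in \S\ref{s:alg}. In \S\ref{s:main} we state the smoothness of $X$ as Proposition \ref{p:key} and deduce the three theorems. That proposition is proved in \S\ref{s:I} and \S\ref{s:II}.

\subsection{Notations and conventions}
We put $k=\overline\F_q$. The $p$-Frobenius is $\sigma$, so that $\varphi=\sigma^d$. An $F$-isocrystal over $\F_q$ is an isocrystal with a $\varphi$-structure, and we extend coefficients to $\Qpb$ when needed. Slopes and Newton points are normalized so that the slopes of an abelian variety lie in $[0,1]$. For a reduced $\F_p$-algebra $R$ and $e\in\Z$ we write $R^{p^e}=\sigma^e(R)\subset R^{\pf}$.

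\section{Notations and preliminaries}\label{s:prelim}
\subsection{Basic notations}
We keep the notation of \S\ref{ss:main} and the hypotheses of Theorem A. Let $\fg=\Lie G$. For a facet $\ff$, let $\cG_\ff$ be the parahoric group scheme generated by $T$ and the root subgroups $U_\alpha(p^n\,\cdot)$ with $\alpha+n\geq0$ on $\ff$. Let $\alpha_i$ be the gradient of the simple affine root vanishing on $\ff_i$.

Fix points $x_i\in\bar\ff_i$ which realize $\delta=\delta(\underline w)$. Put $\varepsilon=(d-\delta)/N>0$, and define
\begin{equation}\label{e:r}
r_1=0,\qquad r_{i+1}=r_i+\|x_{i+1}-x_i\|+\varepsilon,\qquad\text{so that }r_{N+1}=d.
\end{equation}

For small $K$, the group $\Gamma_K=I(F)\cap K$ is a torsion free cocompact lattice in $I(\Q_q)$, with Zariski dense image in $G$. By strong approximation, $I(\A^p)=I(F)K$.

\subsection{Witt vectors}\label{ss:witt}
For a reduced $\F_p$-algebra $R$, put $\WW(R)=\bigcup_mW(R^{p^{-m}})$. Since $p^mW(R^{p^{-m}})=V^mW(R)$, we have
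$$\WW(R)[1/p]=W(R)[1/p],\qquad\WW(R)=W(R)[1/p]\cap W(R^{\pf}).$$
The ring $\WW(R)$ is henselian along $p$, with completion $W(R^{\pf})$. We shall use two facts.
\begin{itemize}
\item[(W1)] Let $B$ be a $p$-torsion free ring, henselian along $p$, with completion $\widehat B$. For a smooth affine $B[1/p]$-scheme, the $B[1/p]$-points are dense in the $\widehat B[1/p]$-points \cite[Proposition 5.4.21]{GR}.
\item[(W2)] If $R$ is perfect, a $G$-torsor over $W(R)[1/p]$ becomes trivial after an arc-cover of $\Spec R$ \cite[\S11]{Ans}.
\end{itemize}

\subsection{$F$-isocrystals}
Let $Z$ be a smooth connected variety over a finite field, and fix $\Qpb\cong\Qlb$. An $F$-isocrystal and a lisse $\Qlb$-sheaf are \emph{companions} if they have the same Frobenius polynomials at all closed points.
\begin{itemize}
\item[(F1)] Restriction from overconvergent to convergent $F$-isocrystals is fully faithful. For either kind, restriction to a dense open subset is fully faithful, and is an equivalence if the complement has codimension at least $2$ \cite[\S5]{Ke2}.
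\item[(F2)] An overconvergent $F$-isocrystal of rank one is a constant twist of one of finite order. Taking companions gives a bijection between irreducible overconvergent $F$-isocrystals and irreducible lisse sheaves, both with determinant of finite order, and these objects are pure of weight $0$ \cite{Laf,Abe,AE,Ke3}. If one of two such companions has connected monodromy group, the other has the same group and tautological representation \cite{DA}.
\item[(F3)] Pure lisse sheaves and pure overconvergent $F$-isocrystals are geometrically semisimple \cite{Del,AC}.
\item[(F4)] Given an overconvergent $F$-isocrystal and a projective compactification of $Z$, there is a smooth projective alteration with normal crossings boundary on which it extends to a logarithmic $F$-isocrystal with nilpotent residues. Such extensions are functorial and compatible with tensor products \cite{Ke1}, \cite[\S7]{Ke2}.
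\item[(F5)] The direct image of an isocrystal along a smooth proper morphism of smooth varieties is an isocrystal, and its formation commutes with base change \cite{DTZ}.
\end{itemize}
In particular, suppose that Frobenius acts trivially on an overconvergent $F$-isocrystal at one closed point. Then by (F2) all its constituents have determinant of finite order, and it is pure of weight $0$.

\subsection{Lefschetz theorems}
Let $X$ be a normal projective variety of dimension at least $3$. Let $A$ be an ample effective Cartier divisor contained in the smooth locus $U$, and let $\widehat X$ be the completion along $A$. Every open neighborhood of $A$ has finite complement. We have the following, by \cite[X, XII]{SGA2}.
\begin{itemize}
\item[(L1)] Completion is fully faithful on vector bundles over any open neighborhood of $A$, and every vector bundle on $\widehat X$ comes from some such neighborhood.
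\item[(L2)] The map $\pi_1(A)\to\pi_1(U)$ is an isomorphism.
\end{itemize}

\section{Displays}\label{s:disp}
\subsection{Imperfect models of parahoric groups}
Let $\ff$ be $\fa$ or one of its panels, let $x\in\bar\ff$, and let $r\in\mathbb R$. For $\chi\in X^*(T)$, let $n_\chi$ be the least integer such that $\chi+n_\chi\geq0$ on $\ff$. For a reduced $\F_q$-algebra $R$, put
$$B_\chi(R)=\Big\{\sum_{n\geq n_\chi}p^n[y_n]\ \Big|\ y_n\in R^{p^{\lceil r-\chi(x)-n\rceil}}\Big\}=p^{n_\chi}W\big(R^{p^{\lceil r-\chi(x)-n_\chi\rceil}}\big).$$
Since $\chi(x)+n_\chi\geq0$ and $n_{\chi+\chi'}\leq n_\chi+n_{\chi'}$, we have $B_\chi B_{\chi'}\subset B_{\chi+\chi'}$. Grade $\Z_p[G]$ by the conjugation action of $T$, so that the coordinate on $U_\alpha$ has degree $\alpha$. We define
$$\cH_{\ff,x,r}(R)=\{g\in\cG_\ff(W(R^{\pf}))\mid f(g)\in B_\chi(R)\text{ for all }\chi\text{ and all }f\in\Z_p[G]_\chi\}.$$

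\begin{lem}
On reduced algebras this functor is represented by a reduced, formally smooth, affine group scheme with perfection $L^+\cG_\ff$. Its big cell is
$$\prod_{\alpha<0}U_\alpha(B_\alpha)\times T(B_0)\times\prod_{\alpha>0}U_\alpha(B_\alpha)\cong T\times\A^\infty.$$
\end{lem}
\begin{proof}
The comultiplication and the antipode respect the grading, so $\cH_{\ff,x,r}(R)$ is a group. It contains $T(B_0)$ and the $U_\alpha(B_\alpha)$. If $\ff$ is a panel, it therefore contains a representative $\dot s$ of the corresponding reflection.

The big cell of $G$ is the non-vanishing locus of a function of degree $0$. Suppose that $g\in\cH_{\ff,x,r}(R)$ lies in the big cell of $\cG_\ff$. The value of this function at $g$ is a unit in $W(R^{\pf})$, hence in $B_0(R)$. So the coordinates of $g$ lie in the $B_\alpha(R)$ and $B_0(R)$. The big cell is all of $L^+\cG_\ff$ if $\ff=\fa$, and otherwise covers it together with its translate by $\dot s$. This gives representability. The scheme is affine because its perfection is.
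\end{proof}

We use on the big cell the coordinates $z$ defined by $y_n=z^{p^{\lceil r-\chi(x)-n\rceil}}$, for $\chi\in\Phi\cup\{0\}$. If $r'-r\geq\|x'-x\|$, then the inclusion of points defines a faithfully flat homomorphism
\begin{equation}\label{e:iso}
\cH_{\ff,x',r'}\longrightarrow\cH_{\ff,x,r}.
\end{equation}
It raises each coordinate to a power $p^j$ with $j\geq0$. If $x'=x$ and $r'\geq r+1$, then all $j$ are positive and the differential is zero. Moreover, $\varphi$ induces an isomorphism $\cH_{\ff,x,r}\cong\cH_{\ff,x,r+d}$.

\subsection{Deformation theory}\label{ss:def}
Put $\cI_i=\cH_{\fa,x_i,r_i}$ and $\cK_i=\cH_{\ff_i,x_i,r_i}$. Then $\cI_i$ is a Cartier divisor in $\cK_i$, cut out in the big cell by one coordinate. Let $u_i:\A^1\to\cK_i$ be the corresponding coordinate axis. By \eqref{e:r} and \eqref{e:iso} we have homomorphisms $\phi_i:\cI_{i+1}\to\cI_i$. We identify $\cI_1$ with $\cI_{N+1}$ through $\varphi$. The group $\cI=\prod_{i=1}^N\cI_i$ acts on
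$$\cK_S=\prod_{i\in S}\cK_i\times\prod_{i\notin S}\cI_i\qquad\text{by}\qquad(g\cdot h)_i=h_i^{-1}g_i\,\phi_i(h_{i+1}).$$

\begin{defn}
We put $\cD_S=[\cK_S/\cI]$ and $\cD=\cD_{\{1,\dots,N\}}$. A \emph{display of type $S$} on an $\F_q$-scheme $Z$ is a map $Z\to\cD_S$, that is, an $\cI$-torsor $\cP\to Z$ with an equivariant map $g:\cP\to\cK_S$. A \emph{frame} is a section of $\cP$.
\end{defn}

The group $\cI$ is a countable inverse limit of split solvable groups. Hence frames exist Zariski locally, and the vector bundles associated with $\cP$ are iterated extensions of line bundles attached to characters of $\cI$. The divisor $\cI_i\subset\cK_i$ gives a line bundle $\Ok(D_i)$ on $\cD$ with a section $\theta_i$. The substack $\cD_S$ is defined by $\theta_i=0$ for $i\notin S$.

For $z=(z_i)_{i\in S}$ we write $u(z)g$ for the tuple $(u_i(z_i)g_i)_i$, where $z_i=0$ for $i\notin S$.

\begin{prop}\label{p:GM}
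Let $J$ be a nilpotent ideal of an $\F_q$-algebra $R$, and let $g,g'\in\cK_S(R)$ be congruent modulo $J$. There are unique $z\in J^S$ and $h\in\cI(R)$ with $h\equiv1\bmod J$ such that $g'\cdot h=u(z)g$.
\end{prop}
\begin{proof}
Suppose first that $J^2=0$. Write $g_i'=(1+\zeta_i)g_i$ and $h_i=1+\eta_i$, where $\zeta_i$ and $\eta_i$ are Lie algebra elements with coordinates in $J$. Acting by $h$ replaces $\zeta_i$ by $\zeta_i-\eta_i+\Ad(g_i)d\phi_i(\eta_{i+1})$. Let $\mathrm{pr}:\Lie\cK_i\to\Lie\cI_i$ be the coordinate projection. We must show that there is a unique $\eta$ for which $\mathrm{pr}$ kills these elements. It suffices to show that the operator
$$\Theta:(\eta_i)\longmapsto\big(\mathrm{pr}\,\Ad(g_i)\,d\phi_i(\eta_{i+1})\big)$$
is nilpotent.

For $v\geq0$, let $\Fil^v\subset\Lie\cK_i$ be the image of $\Lie\cH_{\ff_i,x_i,r_i+v}$. It is a coordinate subspace, so it is preserved by $\mathrm{pr}$, and it meets $\Lie\cI_i$ in the image of $\Lie\cH_{\fa,x_i,r_i+v}$. It is preserved by $\Ad(\cK_i)$ because \eqref{e:iso} is faithfully flat. By \eqref{e:r}, the map $\cH_{\fa,x_{i+1},r_{i+1}+v}\to\cI_i$ factors through $\cH_{\fa,x_i,r_i+v+\varepsilon}$. Hence $\Theta(\Fil^v)\subset\Fil^{v+\varepsilon}$. Since $\Fil^1=0$, the operator $\Theta$ is nilpotent.

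The general case follows by induction on the powers of $J$, because $u(z+z')\equiv u(z')u(z)\bmod J^{m+1}$ when $z$ has entries in $J$ and $z'$ has entries in $J^m$.
\end{proof}

Thus lifts of a display along a nilpotent thickening have no automorphisms. Lifts along a square zero ideal $J$ form a torsor under $\mathcal T\otimes J$, for a vector bundle $\mathcal T$ of rank $|S|$. For $g_0\in\cK_S(k)$, the display $u(t)g_0$ over $k[[t]]=k[[t_i\mid i\in S]]$ is the universal deformation of $g_0$.

A display on a smooth scheme or smooth formal scheme $Z$ has a Kodaira--Spencer map $T_Z\to\mathcal T$. We call it \emph{versal} if this map is an isomorphism. Comparing torsors of lifts, we see that this holds if and only if $Z\to\cD_S$ is formally \'etale. In that case the $\theta_i$, $i\in S$, define smooth divisors which meet transversally, and the preimage of each $\cD_{S'}$ is versal of type $S'$.

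\subsection{Hasse invariants}\label{ss:hasse}
\begin{lem}\label{l:hasse}
One can attach to each display on a reduced noetherian scheme $Z$ a class $L\in\Pic(Z)_\Q$, compatibly with pullback, such that the following hold.
\begin{enumerate}
\item For each $S$ there are positive rational numbers $a_i^S$ such that $L=\sum_{i\in S}a_i^S[\Ok(D_i)]$ for all displays of type $S$.
\item If the display has type $S$ and the $\theta_i$, $i\in S$, vanish nowhere, then the line bundles attached to characters of $\cI$ are torsion.
\item If $Z$ is proper over a field, then $L$ is nef.
\end{enumerate}
\end{lem}
\begin{proof}
We may compute on $Z^{\pf}$. Let $\lambda_i(\chi)$ be the class attached to the character $\chi$ of the torus of $\cI_i^{\pf}=L^+\cG_\fa$, and put $\lambda_{N+1}=q\lambda_1$. The reductive quotient of $\cG_{\ff_i}$ has roots $\pm\alpha_i$. Its characters, evaluated on $g_i$, show that $\lambda_{i+1}(\chi)=\lambda_i(\chi)$ when $\langle\chi,\alpha_i^\vee\rangle=0$. So there is a class $\eta_i$ with
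$$\lambda_{i+1}(\chi)-\lambda_i(\chi)=\langle\chi,\alpha_i^\vee\rangle\,\eta_i\qquad\text{for all }\chi,$$
and $\eta_i=0$ if $i\notin S$. Summing over $i$, we get $(q-1)\lambda_1(\chi)=\sum_j\langle\chi,\alpha_j^\vee\rangle\eta_j$.

On the adjoint group $\mathrm{PGL}_2$ of the reductive quotient, consider the square of the lower left entry divided by the determinant. It shows that $\Delta_i=\frac12(\lambda_i(\alpha_i)+\lambda_{i+1}(\alpha_i))$ is a fixed positive multiple of $[\Ok(D_i)]$. With $c_{ij}=\langle\alpha_i,\alpha_j^\vee\rangle$, we obtain
$$\Delta_i=\eta_i+\sum_{j<i}c_{ij}\eta_j+\frac1{q-1}\sum_jc_{ij}\eta_j .$$

Put $m_j=14^{N-j}$ and $L=\sum_jm_j\eta_j$. We look for numbers $\beta_i$ with $L=\sum_{i\in S}m_i\beta_i\Delta_i$. Comparing the coefficients of the $\eta_j$, $j\in S$, gives a linear system $(1+C)\beta=(1,\dots,1)$. Since $|c_{ij}|\leq3$, the operator norm of $C$ for the supremum norm is at most
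$$\frac3{13}+\frac{3\cdot14^N}{13(q-1)}\leq\frac6{13}<\frac12 .$$
So $1+C$ is invertible and all $\beta_i$ are positive. This proves (1).

In (2) the $\Delta_i$, $i\in S$, vanish. By invertibility so do all $\eta_j$, and hence all $\lambda_i(\chi)$. For (3), apply (1) on a complete curve, taking $S$ to be the set of $i$ such that $\theta_i$ is not identically zero on it.
\end{proof}

\subsection{The isocrystal of a display}
In a frame over a reduced ring $R$, put $b=g_1\cdots g_N\in G(W(R)[1/p])$. A change of frame replaces $b$ by $h_1^{-1}b\varphi(h_1)$. So a display determines, locally on the base, a $G$-torsor $\cQ(R)$ over $W(R)[1/p]$ with a $\varphi$-structure.

\begin{prop}\label{p:cris}
A display on a smooth variety $Z$ over a finite extension of $\F_q$ determines a tensor functor $\cE_G$ from representations of $G$ to convergent $F$-isocrystals on $Z$, compatibly with pullback. Its value on the divided power thickening $W(R)\to R$ is $\cQ(R)$. The slopes of $\cE=\cE_G(\fg)$ lie in $[-\delta/d,\delta/d]$.
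\end{prop}
\begin{proof}
This is a variant of Dwork's trick. We view $G$ in $\mathrm{GL}(\fg)$, and $c$ denotes various constants. Assume that $Z=\Spec R$ has a frame, and put $b^{(n)}=b\varphi(b)\cdots\varphi^{n-1}(b)$. The element $g_i$ preserves the Moy--Prasad norm on $\fg$ at $x_i$, and the norms at $x_i$ and $x_{i+1}$ differ by a factor of at most $p^{\|x_{i+1}-x_i\|}$. Hence
\begin{equation}\label{e:growth}
b^{(n)}\big(\fg\otimes W(R^{\pf})\big)\subset p^{-\lceil n\delta\rceil-c}\,\fg\otimes W(R^{\pf}).
\end{equation}
This gives the bound on the slopes.

Let $R_2=R^{\pf}\otimes_RR^{\pf}$, let $J$ be the kernel of $R^{\pf}\otimes_{\F_q}R^{\pf}\to R_2$, and let $B=A_{\mathrm{cris}}(R_2)$. By Drinfeld \cite{Dr}, an isocrystal on $Z$ is the same as a finite projective $W(R^{\pf})[1/p]$-module with a descent datum over $B[1/p]$. Let $\mathfrak k$ be the kernel of the divided power homomorphism $B\to W(R_2)$. We claim that
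\begin{equation}\label{e:contr}
\sigma^m(W(J))\subset p^m\mathfrak k\qquad\text{for all }m\geq0.
\end{equation}
Indeed, $\sigma^m(\sum_iV^i[j_i])=\sum_{i<m}p^i[j_i]^{p^{m-i}}+p^m\sum_{i\geq m}V^{i-m}[j_i]$. Here $[j_i]^{p^{m-i}}$ is $(p^{m-i})!$ times a divided power of $[j_i]$, and this divided power lies in $\mathfrak k$.

Let subscripts $1,2$ denote the two pullbacks to $B[1/p]$, and put $\gamma_n=b^{(n)}_1(b^{(n)}_2)^{-1}$. Then
$$\gamma_{n+1}\gamma_n^{-1}=b_1^{(n)}\,\varphi^n(b_1b_2^{-1})\,(b_1^{(n)})^{-1}.$$
As $b$ is defined over $W(R)[1/p]$, the entries of $b_1b_2^{-1}-1$ lie in $p^{-c}W(J)$. By \eqref{e:contr}, for large $n$ the logarithm of $\varphi^n(b_1b_2^{-1})$ converges. It is a derivation of a semisimple Lie algebra, so it equals $\ad(\xi_n)$ with $\xi_n\in p^{nd-c}\mathfrak k\otimes\fg$. Therefore $\gamma_{n+1}\gamma_n^{-1}=\exp\ad(b_1^{(n)}\xi_n)$. By \eqref{e:growth} and $\delta<d$, the $\gamma_n$ converge to some $\gamma\in G(B[1/p])$ with $\gamma\equiv1\bmod\mathfrak k[1/p]$.

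Each $\gamma_n$ satisfies the cocycle condition, and $\gamma_{n+1}=b_1\varphi(\gamma_n)b_2^{-1}$. So $\gamma$ is a descent datum compatible with Frobenius. It defines $\cE_G$, which is convergent because it has a Frobenius structure. The same estimate, applied to a change of frame in place of $b$, shows that $\cE_G$ does not depend on the frame. So the construction glues.

Finally, $W(R)[1/p]$ is the equalizer of the two maps $W(R^{\pf})[1/p]\to W(R_2)[1/p]$, and $\gamma$ maps to $1$ in $G(W(R_2)[1/p])$. Hence the value of $\cE_G$ on $W(R)$ is $\cQ(R)$.
\end{proof}

\subsection{The spherical case}
The rule $g_i=y_i^{-1}y_{i+1}$ defines an $I(\Q_q)$-invariant map $Y_S^{\pf}\to\cD_S$. For any $\F_q$-algebra $R$ we put
$$Y_S(R)=\cD_S(R)\times_{\cD_S(R^{\pf})}Y_S^{\pf}(R^{\pf}).$$
This functor carries an action of $I(\Q_q)$ and is formally \'etale over $\cD_S$. The preimage of $\cD_{S'}$ in it is $Y_{S'}$.

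\begin{prop}\label{p:sph}
Let $S$ be spherical. Then $Y_S$ is a disjoint union of smooth projective varieties of dimension $|S|$. On each of them $L$ is ample and $\cE_G$ is trivial.
\end{prop}
\begin{proof}
Let $\ff$ be the facet of $\fa$ fixed exactly by the $s_i$, $i\in S$. By Lang's theorem, $Y_S$ is a disjoint union of translates of the subfunctor $Y^0$ where $y_1\in L^+\cG_\ff/L^+\cG_\fa$. We have $Y^0=[\widetilde Y/\cI]$. Here $\widetilde Y\to\cK_S$ is the profinite \'etale cover whose perfection parametrizes the $y\in L^+\cG_\ff$ with $y^{-1}\varphi(y)=g_1\cdots g_N$.

For $m\geq1$, the $m$-th congruence subgroup of $L^+\cG_\ff$ defines a reduced subgroup of each $\cI_i$. It is cut out by finitely many coordinates, is normal in $\cK_i$ for $i\in S$, and is respected by the $\phi_i$. Dividing by these subgroups, we write $Y^0=\varprojlim Y^{(m)}$, where $Y^{(m)}$ is the quotient of a smooth variety by a smooth algebraic group.

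The operator $\Theta$ stays nilpotent on the quotient Lie algebras. So $Y^{(m)}$ is a smooth Deligne--Mumford stack of dimension $|S|$, and the transition maps are \'etale. The perfection of $Y^{(m)}$ does not depend on $m$: it is a closed subscheme of $(L^+\cG_\ff/L^+\cG_\fa)^N$. Hence the transition maps are isomorphisms and $Y^0$ is smooth and projective.

Some character of $\cI$ gives an ample line bundle on this product of flag varieties. By Lemma \ref{l:hasse} (2), every complete curve in $Y^0$ therefore meets one of the divisors $\theta_i=0$, $i\in S$. By induction $L$ is ample on these divisors. Lemma \ref{l:hasse} (1) and the Nakai--Moishezon criterion show that $L$ is ample on $Y^0$.

Finally, $\cE_G$ is trivial on the perfection. So it has slope $0$ and trivial associated $p$-adic local system, and is trivial.
\end{proof}

For spherical $S$ and small $K$ we define
$$X_{S,K}=I(F)\backslash\big(Y_S\times I(\A^p)/K\big)=\Gamma_K\backslash Y_S.$$
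The group $\Gamma_K$ permutes the translates of $Y^0$ freely, with finitely many orbits. So $X_{S,K}$ is smooth and projective.

\section{Algebraization}\label{s:alg}
\subsection{The formal neighborhood of the boundary}\label{ss:setup}
By a \emph{tower of type $S$} we mean a system of smooth projective $\F_q$-schemes $X_{S,K}$ with versal displays of type $S$ and a compatible action of $I(\A^p)$, such that Theorem A (1) holds and $L$ is ample. We have just constructed such towers for spherical $S$.

Now let $S$ be non-spherical. Then $n=|S|\geq3$. Suppose that towers of type $S'$ have been constructed for all $S'\subsetneq S$, equal to the above ones when $S'$ is spherical. Suppose also that we have compatible identifications of $X_{S'',K}$ with the preimage of $\cD_{S''}$ in $X_{S',K}$. We fix $K$ and usually omit it.

In each $X_{S'}$ the smaller strata form a strict normal crossings divisor. Gluing successively along these divisors, we obtain a proper scheme $D=\varinjlim_{S'\subsetneq S}X_{S'}$. Frames extend locally from closed subschemes, since $\cI$ is the product of a torus and an affine space. So the displays glue to a display on $D$.

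We call $\bigcup_{|S'|\leq1}X_{S'}$ the \emph{skeleton}. The scheme $Y_\emptyset$ is the set of chambers of the building of $G(\Q_q)$. The scheme $Y_{\{i\}}$ consists of one projective line for each panel of type $s_i$, passing through the adjacent chambers. As all types occur in $S$, the skeleton is geometrically connected. Since $L$ is ample, every geometric component of every $X_{S'}$ meets $X_\emptyset$. Hence $D$ is geometrically connected.

\begin{prop}\label{p:thick}
There is a smooth formal scheme $\fX$ of dimension $n$ with reduced subscheme $D$, and a versal display of type $S$ on $\fX$ extending that on $D$, such that $D$ is defined by $\prod_{i\in S}\theta_i=0$. These data are unique up to unique isomorphism.
\end{prop}
\begin{proof}
Uniqueness follows from formal \'etaleness, and holds over every open subset of $D$. So it suffices to prove existence near a closed point $y$. Let $S_0$ be minimal with $y\in X_{S_0}$, and choose a frame near $y$. For $i\in S\setminus S_0$, the element $g_i$ lies in the big cell near $y$, and we let $z_i$ be its coordinate cutting out $\cI_i$. Choose further functions $z_i$, $i\in S_0$, which restrict to \'etale coordinates on $X_{S_0}$.

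Near $y$, the $z_i$ define compatible \'etale maps $X_{S'}\to\A^{S'}$ for $S_0\subset S'\subsetneq S$. They glue to an \'etale map from $D$ to the divisor $\prod_{i\in S\setminus S_0}z_i=0$ in $\A^S$. This map lifts to an \'etale map from an affine formal scheme $\mathfrak U$ to the completion of $\A^S$ along that divisor.

Lift $g$ to $\mathfrak U$ coordinate by coordinate, in such a way that the distinguished coordinate of $g_i$ remains $z_i$ for $i\in S\setminus S_0$. At $y$, the Kodaira--Spencer map is injective on the tangent space of $X_{S_0}$, and the normal directions are detected by the $\theta_i$. So the display is versal near $y$.
\end{proof}

\subsection{Filling in}
Let $A$ be an integral multiple of the $\Q$-divisor $\sum_{i\in S}a_i^S\operatorname{div}(\theta_i)$ on $\fX$ which is an effective Cartier divisor. Put $\cL=\Ok(A)$, with canonical section $h$. By Lemma \ref{l:hasse} (1), $\cL$ is ample on every component of $D$. Thus $A$ is a projective Cohen--Macaulay scheme of pure dimension $n-1\geq2$, and $\cL|_A$ is ample.

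\begin{prop}\label{p:rossi}
There is a normal projective variety $X$ which contains $A$ as an ample divisor, and whose completion along $A$ is $\fX$.
\end{prop}
\begin{proof}
By Serre vanishing and duality, $H^1(A,\cL^m)=0$ for $|m|\gg0$ and $H^0(A,\cL^m)=0$ for $m\ll0$. We have $H^j(\fX,\cL^m)=\varprojlim_eH^j(eA,\cL^m)$, so this group vanishes for $j\leq1$ and $m\ll0$. The exact sequences
$$0\to\cL^{m-1}\xrightarrow{\ h\ }\cL^m\to\cL^m|_A\to0$$
then show that it is finite dimensional for $j\leq1$ and all $m$. For $m\gg0$ the maps $H^1(\fX,\cL^{m-1})\to H^1(\fX,\cL^m)$ are surjective, so they are eventually bijective. Hence $H^0(\fX,\cL^m)\to H^0(A,\cL^m)$ is surjective for $m\gg0$.

Let $R=\bigoplus_{m\geq0}H^0(\fX,\cL^m)$. For each $e$, the ring $R/h^e$ agrees with $\bigoplus_mH^0(eA,\cL^m)$ in large degrees. In particular $R/h$, and hence $R$, is finitely generated, and the completion of $\Proj R$ along $h=0$ is $\fX$. So $\Proj R$ is smooth along the connected ample divisor $A$. We let $X$ be the normalization of the irreducible component containing $A$.
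\end{proof}

Let $U\subset X$ be the smooth locus and let $\Sigma=X\setminus U$. The set $\Sigma$ is finite, since it is closed and disjoint from $A$.

\subsection{Extending the display}
\begin{prop}\label{p:ext}
The display on $\fX$ extends uniquely to a versal display on $U$. The zero scheme of $\prod_{i\in S}\theta_i$ in $U$ is $D$.
\end{prop}
\begin{proof}
We view $\cP$ as an exact tensor functor on representations of $\cI$. By (L1), the bundle attached to a representation extends to a neighborhood $U'\subset U$ of $A$, as an iterated extension of line bundles. On the punctured spectrum of a regular local ring of dimension at least $3$, all line bundles are trivial and $H^1(\Ok)=0$. Therefore the direct image of this bundle to $U$ is locally free, and taking direct images preserves exact sequences of such bundles. By (L1) we obtain an exact tensor functor, that is, an $\cI$-torsor on $U$.

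The map $g$ is a homomorphism to $\Ok$ from an algebra which is a union of associated bundles. So it also extends by (L1). The degeneracy locus of the Kodaira--Spencer map is a divisor in $U$ whose closure misses the ample divisor $A$, so it is empty. For the same reason the $\theta_i$ have no zeros outside $D$.
\end{proof}

\begin{rem}\label{r:purity}
The same argument shows that on a smooth variety of dimension at least $3$, a versal display on the complement of a finite set extends uniquely to a versal display.
\end{rem}

These constructions are functorial, so $I(\A^p)$ acts on the system of the $X=X_K$ and on the displays. For $K'$ open and normal in $K$, the map $\fX_{K'}\to\fX_K$ is an \'etale $K/K'$-torsor. It induces a finite map $X_{K'}\to X_K$, which is \'etale near $A$. By purity of the branch locus, it is a $K/K'$-torsor over $U$. In particular the local systems $\LL_\tau$ are defined on $U$.

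\section{The main result}\label{s:main}
\subsection{The key proposition}
\begin{prop}\label{p:key}
In the situation of \S\ref{s:alg}, the following hold.
\begin{enumerate}
\item The $F$-isocrystal $\cE$ on $U$ is overconvergent with monodromy group $G$. For every isomorphism $\Qpb\cong\Qlb$ it is a companion of some $\LL_\tau$.
\item The variety $X$ is smooth.
\end{enumerate}
\end{prop}
Part (1) is proved in \S\ref{s:I} and part (2) in \S\ref{s:II}. We first draw the consequences.

\subsection{Proofs of the theorems}
\begin{proof}[Proof of Theorem A]
By Propositions \ref{p:ext} and \ref{p:key} (2), the varieties $X_{S,K}:=X_K$ of \S\ref{s:alg} are smooth and carry versal displays. The class $L$ is a positive multiple of the ample class $A$. So they form a tower of type $S$, whose strata are the given towers. By induction we obtain a tower of type $\{1,\dots,N\}$. It is geometrically connected because $D$ is. Parts (1)--(3) hold by construction, the affineness coming from Lemma \ref{l:hasse} (1). Part (4) is Proposition \ref{p:key} (1).
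\end{proof}

\begin{proof}[Proof of Theorem B]
The element $\mu(p)$ acts on the apartment as translation by $-\mu$. For general $v\in\fa$, the segment from $v$ to $v-\mu$ crosses $N=\langle2\rho,\mu\rangle$ walls, one at a time. This gives a reduced word $\underline w$ for $\mu(p)$. It contains every simple reflection, as the translation has infinite order. Folding the segment into $\bar\fa$ gives a closed path of length $\|\mu\|$, so $\delta(\underline w)\leq\|\mu\|<d$. Moreover $N<|\Phi^+|d$, so $14^N<q$, and Theorem A applies.

On the open stratum, $b$ lies in the Iwahori double coset of $\mu(p)$. Translations are straight, so this double coset lies in a single $\varphi$-conjugacy class \cite[\S3]{He}.
\end{proof}

\begin{proof}[Proof of Theorem C]
Suppose that $\LL_\tau|_{X'}$ lies in the category generated by $H^1$ of an abelian scheme. After shrinking $X'$ and passing to a cover, we may assume that $X'$ is smooth, that it maps to the open stratum, and that the monodromy group of $H^1$ is connected. This group surjects onto $G$. Since $G$ has type $E_8$, its reductive quotient has the form $G\times M$. So $H^1$ has a constituent $V\otimes V'$, with $V$ a non-trivial irreducible representation of $G$.

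All roots are weights of $V$. Hence at any closed point, for each root $\alpha$, two Frobenius eigenvalues on $H^1$ have ratio $\alpha(\mathrm{Frob})^2$. By Theorem A (4), one of these ratios has slope $2\|\nu\|>1$. This is impossible, since the slopes of $H^1$ lie in $[0,1]$.
\end{proof}

\section{Proof of the key proposition, Part I}\label{s:I}
We keep the notation of \S\ref{s:alg}, and fix a point $o\in X_\emptyset(\F_q)$. Frobenius acts trivially on the fibers of $\cE$ and $\LL_\tau$ at $o$.

\subsection{Overconvergence}
\begin{lem}\label{l:mono}
The convergent $F$-isocrystal $\cE$ on $U$ has monodromy group $G$. In particular it is absolutely irreducible.
\end{lem}
\begin{proof}
The functor $\cE_G$ embeds the monodromy group in $G$. For $\gamma\in\Gamma_K$, a gallery from a chamber above $o$ to its translate by $\gamma$ gives a closed chain of lines in the skeleton. On each line $\cE_G$ is trivial by Proposition \ref{p:sph}, and hence so are all subquotients of its values. Parallel transport along the chain is therefore an element of the monodromy group. These elements form a conjugate of the image of $\Gamma_K$, which is Zariski dense.
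\end{proof}

\begin{prop}\label{p:over}
The $F$-isocrystal $\cE$ is overconvergent on $U$.
\end{prop}
\begin{proof}
By \cite{Poo} there is a smooth hypersurface section $Z$ of $X$ which is contained in $U$ and passes through $o$. As $Z$ is proper, $\cE|_Z$ is overconvergent. Let $\cE_0$ be an irreducible quotient of $\cE|_Z$. Its determinant has finite order, because $o\in Z$. By (L2), its $\ell$-adic companion extends to an irreducible lisse sheaf on $U$. Let $\cE'$ be the overconvergent companion of this sheaf on $U$. Then $\cE'|_Z\cong\cE_0$. So $\mathcal M=\mathcal Hom(\cE,\cE')$ has a non-zero horizontal, Frobenius invariant section over $Z$.

Put $Z$ in a pencil of hypersurfaces through $o$. Over a neighborhood $B\subset\mathbb P^1$ of the point corresponding to $Z$, we obtain a smooth projective family $f:\mathcal Z\to B$ with geometrically connected fibers. It has a birational map $\mathcal Z\to U$ and a section which is contracted to $o$. By (F5), restriction to this section embeds $f_*\mathcal M$ in a trivial isocrystal. Hence $f_*\mathcal M$ is trivial, and our section over $Z$ extends to $\mathcal Z$. The extension is unique, so it is Frobenius invariant.

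We obtain a non-zero map $\cE\to\cE'$ over a dense open subset of $U$, and hence over $U$ by (F1). It is injective by Lemma \ref{l:mono}, and $\operatorname{rk}\cE'\leq\operatorname{rk}\cE$. So it is an isomorphism.
\end{proof}

\subsection{Comparison with the tower}
\begin{proof}[Proof of Proposition \ref{p:key} (1)]
By (F1) and Lemma \ref{l:mono}, the overconvergent monodromy group of $\cE$ is also $G$. Let $\LL$ be the companion of $\cE$. By (F2) its monodromy group is $G$ in the adjoint representation. Since $G$ is simple, this is also its geometric monodromy group. We now work over $k$.

We claim that a connected finite \'etale cover of $U$ stays connected over the skeleton. By (L2) it stays connected over $D$. Let $X''$ be a connected cover of a component of some $X_{S'}$ with $|S'|\geq2$. The boundary of $X''$ supports an ample divisor, so it is connected. Also, every non-empty intersection of components of covers of strata contains a point above $X_\emptyset$. The claim follows by induction on the dimension of the strata.

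On each component of $X_{S'}$ with $|S'|\leq2$, the sheaf $\LL$ is a companion of a trivial isocrystal. By (F3) it is geometrically trivial there. So the pullback of $\LL$ to $\bigcup_{|S'|\leq2}Y_{S'}$ has a parallel transport along galleries of the building. Because of the surfaces $Y_{\{i,j\}}$, this transport does not depend on which index $i$ is used for a given type of panel, and it is trivial on closed galleries in residues of rank two. Buildings are simply $2$-connected \cite[Theorem 4.3]{Ron}, so it depends only on the end points.

Thus the restriction of $\LL$ to the skeleton is given by a homomorphism $\Gamma_K\to G(\Qlb)$. By the claim it has Zariski dense image. The group $\Gamma_K$ is an arithmetic lattice of rank at least $2$. By Margulis' superrigidity theorem \cite[Chapter VIII, Theorem C]{Mar}, such a homomorphism is induced by a field embedding $\tau:F\to\Qlb$ and an isogeny $I\otimes_\tau\Qlb\to G$. So $\LL\cong\LL_\tau$ on the skeleton, and hence on $U_k$ by the claim.

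Over $\F_q$, these two geometrically irreducible sheaves differ by a constant twist. The twist is trivial, as one sees at $o$.
\end{proof}

\subsection{Good reduction}
\begin{prop}\label{p:good}
There is a smooth projective variety $\tX$ with a generically finite surjection $\pi:\tX\to X$, such that $\pi^{-1}(\Sigma)$ is the support of a divisor and the following hold.
\begin{enumerate}
\item The pullback of $\cE_G$ extends to a functor $\widetilde\cE_G$ with values in $F$-isocrystals on $\tX$, and $\widetilde\cE=\widetilde\cE_G(\fg)$ is pure.
\item The pullback of the display extends to a display on $\tX$, whose torsors $\cQ(R)$ are the values of $\widetilde\cE_G$ on $W(R)$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $\tX$ as in (F4). The Lie bracket extends to the logarithmic extension of $\cE$, and the Killing form stays perfect. So at a general closed point of a boundary divisor, the fiber is a semisimple Lie algebra with a Frobenius. The residue is a nilpotent derivation, which shifts slopes by $1$. If it is non-zero, then so is its square by the Jacobson--Morozov theorem, and two slopes differ by $2$. But the slopes lie in $[-\delta/d,\delta/d]\subset(-1,1)$, by Proposition \ref{p:cris} and the semicontinuity of Newton polygons. So all residues vanish, and $\cE$ extends to $\tX$.

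Every representation of $G$ is a summand of a sum of tensor powers of $\fg$, so $\cE_G$ extends by (F1). The extension is pure, because Frobenius acts trivially at points above $o$. This proves (1), which persists under further alterations.

For $\Spec R\subset\tX$, let $\widetilde\cQ(R)$ be the $G$-torsor over $W(R)[1/p]$ given by $\widetilde\cE_G$. By (W2) it becomes trivial over $W(R')[1/p]$ for a perfect arc-cover $R'$. Write $R'$ as a filtered colimit of perfections $R_j$ of finitely generated $R$-algebras. These are $h$-covers, as $R$ is noetherian. By (W1) applied to $\varinjlim W(R_j)$, the torsor is already trivial over some $W(R_j)[1/p]$. After a further alteration we may therefore assume that, Zariski locally on $\tX$, it is trivial over $W(R^{\pf})[1/p]$.

The Iwahori lattices in $\widetilde\cQ$ then form a bundle of affine flag varieties over $\tX^{\pf}$, which is ind-proper \cite{BS}. The display gives $N$ sections of it over $\pi^{-1}(U)$. Replace $\tX$ by a smooth projective alteration of a model of the closure of their joint graph, such that the preimage of $\Sigma$ is a divisor. Then the $N$ lattices extend to $\tX^{\pf}$. The conditions on their relative positions are closed, so they continue to hold.

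By (W1), each lattice is locally trivialized by a section of $\widetilde\cQ(R)$ over $\WW(R)[1/p]$. With these trivializations, the elements $g_i$ and the transition functions are points of parahoric groups over $W(R)[1/p]\cap W(R^{\pf})=\WW(R)$. The same holds for the comparison with the given display over $\pi^{-1}(U)$. Now $\cG_\ff(\WW(R))=\bigcup_m\cH_{\ff,x,r}(R^{p^{-m}})$, and there are finitely many charts. So (2) holds after replacing $\tX$ by a Frobenius cover.
\end{proof}

\section{Proof of the key proposition, Part II}\label{s:II}
We extend scalars to $k$ and replace $\tX$ by a connected component. Suppose that $x\in\Sigma$. Let $\widehat\Ok$ be the completed local ring of $X$ at $x$, and put $\tX_x=\tX\times_X\Spec\Ok_{X,x}$. Let $E$ be a connected component of the reduced fiber over $x$, and let $\cP$ be the $\cI$-torsor of the display on $\tX$.

\subsection{Negativity}
\begin{lem}\label{l:neg}
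\begin{enumerate}
\item The sections $\theta_i$, $i\in S$, vanish nowhere on $\pi^{-1}(\Sigma)$.
\item Every function on the restriction of $\cP$ to $\tX_x\setminus\pi^{-1}(x)$ extends to the restriction of $\cP$ to $\tX_x$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E'\neq0$ be an effective divisor supported over $\Sigma$, and let $M$ be very ample on $\tX$. We have $E'\cdot\pi^*A=0$ and $(\pi^*A)^2\cdot M^{n-2}>0$. The Hodge index theorem gives $E'^2\cdot M^{n-2}<0$. Hence:
\begin{equation}\label{e:neg}
\text{some component of $E'$ contains a dense family of curves $C$ with $E'\cdot C<0$.}
\end{equation}

The equation of $A$ in terms of the $\theta_i$ defines on $\tX$ a divisor $\pi^*A+E'$, with $E'$ effective and supported over $\Sigma$. This divisor is nef by Lemma \ref{l:hasse} (3). So $E'=0$ by \eqref{e:neg}, which proves (1).

A function as in (2) is a section, over $\tX_x\setminus\pi^{-1}(x)$, of a vector bundle $\mathcal V$ associated with $\cP$. By (1) and Lemma \ref{l:hasse} (2), the restriction of $\mathcal V$ to any curve over $x$ is an iterated extension of line bundles of degree $0$. Let $E'$ be the polar divisor of the section. As a section of $\mathcal V(E')$, it does not vanish identically on any component of $E'$. But $\mathcal V(E')|_C$ has no sections if $E'\cdot C<0$. So $E'=0$ by \eqref{e:neg}.
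\end{proof}

\subsection{The display along the fiber}
Choose a frame at a closed point of $E$, and let $g_0\in\cK_S(k)$ be the value of $g$ in it. By a \emph{marking} at a closed point $e\in E$ we mean a frame at $e$ in which $g=g_0$. By Proposition \ref{p:GM}, a marking extends uniquely to a frame over $\widehat\Ok_{\tX,e}$ in which
\begin{equation}\label{e:c}
g=u(c)g_0,\qquad c=(c_i)_{i\in S},\quad c_i\in\mathfrak m_e.
\end{equation}

\begin{prop}\label{p:const}
There is a connected profinite \'etale Galois cover $E_\infty\to E$, whose group $H$ is a subgroup of the stabilizer of $g_0$ in $\cI(k)$, and an $H$-equivariant frame over $E_\infty$ in which $g=g_0$.
\end{prop}
\begin{proof}
\emph{Step 1: all geometric fibers of the display on $E$ are isomorphic to $g_0$.} Let $\Omega\supset k$ be algebraically closed, and let $C$ be a smooth complete curve over $\Omega$ mapping to $E$. Torsion line bundles and classes in $H^1(C,\Ok)$ are killed by finite covers. So by Lemmas \ref{l:neg} (1) and \ref{l:hasse} (2), the pushout of $\cP$ to any algebraic quotient of $\cI$ becomes trivial on a finite cover of $C$. On a suitable such cover, the reduction of $g$ modulo a given power of $p$ is a map to an affine scheme, and is therefore constant.

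Any two points of $E_\Omega$ are joined by a chain of curves. So every point has frames in which $g$ is arbitrarily close to $g_0$. Let $b$ and $b_0$ be the products of the entries of $g$ and $g_0$. The map $h\mapsto h^{-1}b_0\varphi(h)$ is open at $1$, because $\Ad(b_0)\varphi-1$ is surjective on $\fg\otimes W(\Omega)[1/p]$ by the Dieudonn\'e--Manin theorem. So $b=h_1^{-1}b_0\varphi(h_1)$ with $h_1$ close to $1$. The elements $h_{i+1}=g_{0,i}^{-1}h_ig_i$ are then also close to $1$, and $g=g_0\cdot h$.

\emph{Step 2: the statement holds on $E^{\pf}$.} The isomorphisms of the $G$-isocrystal on $E^{\pf}$ with $b_0$ form a pro-\'etale torsor $\mathcal J$ under the $\varphi$-centralizer $J$ of $b_0$ \cite[Theorem I.2.1]{FS}. The $N$ lattices define a map from $\mathcal J$ to a product of affine flag varieties. By Step 1 its image is a single $J$-orbit. Such an orbit is discrete, so the map is locally constant. Hence the frames with $g=g_0$ form an open and closed subsheaf $\mathcal R\subset\mathcal J$. It is a torsor under the stabilizer of $g_0$, which is a compact open subgroup of $J$.

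\emph{Step 3: for any marking at $e$, the $c_i$ in \eqref{e:c} vanish on $E$.} It suffices to check this on each formal branch $\Spec k[[y]]$ at $e$ of a smooth complete curve $C$ mapping to $E$. By Step 1, $\widetilde\cE|_C$ has constant Newton polygon. So it has a slope filtration by convergent $F$-isocrystals \cite[\S4]{Ke2}, and these are overconvergent since $C$ is complete. By Proposition \ref{p:good} (1) and (F3), the underlying isocrystal is the direct sum of the graded pieces.

An isoclinic $F$-isocrystal is constant over $k[[y]]$. Therefore $\widetilde\cE$ has a horizontal basis over $W(k)[[y]][1/p]$, and $\cQ(k[[y]])$ is constant together with its Frobenius. We obtain a section of $\mathcal J$ over $k[[y]]^{\pf}$ which passes through the marking and is defined over $W(k[[y]])[1/p]$. It lies in $\mathcal R$, because $\mathcal R$ is open and closed. By \S\ref{ss:witt} it is a frame over $k[[y^{1/p^m}]]$ for some $m$, in which $g=g_0$. The uniqueness in Proposition \ref{p:GM} shows that $c$ vanishes on the branch.

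\emph{Step 4.} Let $E_\infty\to E$ be the profinite \'etale cover whose perfection is a connected component of $\mathcal R$. Locally, the tautological frame on $E_\infty^{\pf}$ is given by coordinates, each of which is a function on the perfection of a finite \'etale cover of $E$. By Step 3, at each closed point this frame agrees with the frame \eqref{e:c}, which is defined over $\widehat\Ok_{E,e}$. So the coordinates lie in all the completed local rings. By faithful flatness they are functions on $E_\infty$.
\end{proof}

\subsection{Functions of the display}
Each $h$ in the stabilizer of $g_0$ in $\cI(k)$ induces an automorphism $h_*$ of the universal deformation space $\Spf k[[t]]$. Changing a marking by $h$ changes the coordinates $c$ by this automorphism.

\begin{prop}\label{p:exp}
A marking at $e$ determines a local homomorphism $\epsilon:\Ok_{X,x}\to k[[t]]$ with the following properties.
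\begin{enumerate}
\item For $f\in\Ok_{X,x}$ we have $\pi^*f=\epsilon(f)(c)$ in $\widehat\Ok_{\tX,e}$.
\item The matrix $(\partial\epsilon(f)/\partial t_i)_{f,i}$, evaluated at $t=c$, has rank $n$ at every point of $\Spec\widehat\Ok_{\tX,e}$ outside $E$.
\item Each coefficient of $\epsilon(f)$ is the value at the marking of a regular function on $\cP|_E$. Changing the marking by $h$ changes $\epsilon$ by the substitution $h_*$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $V$ be the punctured spectrum of $\Ok_{X,x}$, and let $\cP_V$ be the $\cI$-torsor of the display on $V$. Over $\cP_V$, consider the formal deformation $u(z)g$ of the tautological display. Since $U\to\cD_S$ is formally \'etale, it comes from a unique deformation of the map $\cP_V\to U$. The pullback of $f$ under this deformation is a series $\sum_mf_mz^m$, whose coefficients are functions on $\cP_V$. By Lemma \ref{l:neg} (2), the pullbacks of the $f_m$ are regular on $\cP$ over all of $\tX_x$.

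Write $R=\widehat\Ok_{\tX,e}=k[[y_1,\dots,y_n]]$, and let $\Spec R'$ be the complement of $E$ in $\Spec R$. Put $t=c+z$, so that $R[[z]]=k[[y,t]]$. The display $u(t)g_0$ is a deformation of \eqref{e:c}. By formal \'etaleness it defines a homomorphism
$$\Psi:\Ok_{X,x}\longrightarrow R'[[z]],\qquad\Psi\equiv\pi^*\bmod z .$$
By Proposition \ref{p:GM}, this deformation is isomorphic to $u(z')u(c)g_0$ for some $z'$ with entries in the ideal $(z)$ of $R[[z]]$. Hence $\Psi(f)=\sum_mf_mz'^m$ lies in $R[[z]]=k[[y,t]]$.

We show that $\Psi(f)$ does not depend on $y$. The substitution $y\mapsto y+v$, $t\mapsto t$ extends to a homomorphism $\vartheta:R'[[z]]\to R'[[z,v]]$. It is given by Taylor expansion on $R'$ and by $z\mapsto z+c(y)-c(y+v)$. It is congruent to the inclusion modulo $v$, and it fixes the display $u(t)g_0$. By formal \'etaleness, $\vartheta\circ\Psi=\Psi$. So $\Psi$ takes values in $k[[t]]$, and we define $\epsilon=\Psi$.

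Setting $z=0$ gives (1), and shows that $\epsilon$ is local. Part (2) holds because the Kodaira--Spencer maps of $U$ and of $u(t)g_0$ are both invertible. Setting $y=0$ gives $c=0$ and $z'=z=t$, so the coefficients of $\epsilon(f)$ are the values of the $f_m$ at the marking. The deformations attached to two markings at $e$ differ by the substitution $h_*$, which completes (3).
\end{proof}

\subsection{The singularity is a quotient singularity}
By Proposition \ref{p:const}, each $k$-point of $E_\infty$ gives a marking. Regular functions on $E_\infty$ are constant, since it is a limit of connected reduced proper $k$-schemes. So by Proposition \ref{p:exp} (3), all these markings give the same homomorphism $\epsilon:\widehat\Ok\to k[[t]]$, and $H$ fixes its image.

\begin{prop}\label{p:quot}
The homomorphism $\epsilon$ is finite, and is \'etale on the punctured spectra.
\end{prop}
\begin{proof}
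By Proposition \ref{p:exp} (2), there are $n$ elements in the image of $\epsilon$ with Jacobian determinant $\Delta\neq0$. For $h\in H$, write $h_*(t)=t+\xi$. Since $h_*$ fixes these elements, Taylor's formula shows that each $\Delta\xi_i$ lies in the square of the ideal $(\xi_j)_j$. So either $\xi=0$, or some $\xi_i$ has order at most $\operatorname{ord}\Delta$. The action of $H$ on each Artinian quotient of $k[[t]]$ is continuous, by Proposition \ref{p:GM} applied over the ring of locally constant functions on $H$. Hence an open normal subgroup $H_1\subset H$ acts trivially on $k[[t]]$.

The cover $E_\infty$ lifts uniquely to each infinitesimal neighborhood of $E$ in $\tX$. On these lifts, Propositions \ref{p:GM} and \ref{p:const} give canonical functions $c_i$ as in \eqref{e:c}, and they are fixed by $H_1$. Let $\tX_1$ be the finite \'etale lift of $E_\infty/H_1$ to the component of $\tX\times_X\Spec\widehat\Ok$ containing $E$. By the theorem on formal functions, the $c_i$ lie in $B=H^0(\tX_1,\Ok)$. This is a local domain of dimension $n$, finite over $\widehat\Ok$. By Proposition \ref{p:exp} (1), the composite
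$$\widehat\Ok\xrightarrow{\ \epsilon\ }k[[t]]\xrightarrow{\ t\mapsto c\ }B$$
is the structure map. So $B$ is finite over $k[[t]]$, and the second map is injective for reasons of dimension. Hence $\epsilon$ is finite and $\tX_1\to\Spec k[[t]]$ is surjective.

Every non-closed point of $\Spec k[[t]]$ is thus the image of a point outside $E$ of some $\Spec\widehat\Ok_{\tX,e}$. By Proposition \ref{p:exp} (2), $\epsilon$ is unramified there. Both punctured spectra are regular, so $\epsilon$ is \'etale on them.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Proposition \ref{p:key} (2)]
The punctured spectrum of $k[[t]]$ is simply connected. So by Proposition \ref{p:quot}, the local fundamental group $\Pi$ at $x$ is finite, and the normalization of $\widehat\Ok$ in the universal cover is regular. It suffices to show that $\Pi=1$.

The universal cover descends to the henselization \cite{Elk}. So over some finite field $k'$ there is a smooth variety $X^\sharp\to X$ with an action of $\Pi$ over $X$ and a rational fixed point $x^\sharp$ above $x$, such that $X^\sharp\setminus x^\sharp$ is \'etale over $U$. The group $\Pi$ acts faithfully on the completed local ring at $x^\sharp$. By Remark \ref{r:purity}, the display extends to a $\Pi$-equivariant versal display on $X^\sharp$. By formal \'etaleness, $\Pi$ acts faithfully on the display at $x^\sharp$. Since $G$ is adjoint, it therefore acts faithfully on the fiber $\cE_{x^\sharp}$. This action commutes with the Frobenius $\mathrm{Fr}$ of $k'$.

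Choose $\ell$ such that the image of $K$ in $I(F\otimes\Q_\ell)$ is torsion free, and let $\LL_\tau$ be a companion of $\cE$ on $U$. The finite group $\Pi$ acts trivially on $\LL_\tau$, so $\LL_\tau$ extends to a lisse sheaf at $x$.

Let $h\in\Pi$ and $j\geq1$. Over the extension of $k'$ of degree $j$, let $X^\sharp_h$ be the form of $X^\sharp$ whose Frobenius is twisted by $h$. It maps to $X$ and carries a display. On $X_h^\sharp\setminus x^\sharp$, the isocrystal $\cE$ is overconvergent and is a companion of $\LL_\tau$, because both are pulled back from $U$. By (F1) it is overconvergent on $X_h^\sharp$. By (F2) and the Chebotarev density theorem, the two are then also companions at $x^\sharp$. The Frobenius of $\LL_\tau$ at $x^\sharp$ comes from $x$, so it does not depend on $h$. Therefore
$$\tr(h\,\mathrm{Fr}^j\mid\cE_{x^\sharp})=\tr(\mathrm{Fr}^j\mid\cE_{x^\sharp})\qquad\text{for all }h\in\Pi,\ j\geq1.$$
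Since $\mathrm{Fr}$ is invertible, the identity is a linear combination of its positive powers, and the equality also holds for $j=0$. As $h$ has finite order, it acts trivially on $\cE_{x^\sharp}$. So $\Pi=1$ and $x$ is a smooth point. Hence $\Sigma$ is empty.
\end{proof}

\end{document}
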